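# The elastic manifold below the Larkin mass: the Hessian at the ground state and the cusp of the renormalized disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fyodorov and Le Doussal predicted the Hessian spectrum at the global minimum of a particle, or an elastic manifold, in a high-dimensional Gaussian potential. The prediction was known only above the Larkin mass, where the landscape is trivial. We prove it for every mass and for both short- and long-range disorder, and we show that no eigenvalue lies below the predicted edge. The same method proves the zero-temperature large-$N$ equation of the functional renormalization group, including its cusp. We use the idea of Ben Arous and Kivimae of reading observables off the Parisi formula by perturbing the covariance.

## 1. Introduction

### 1.1 The model

Fix $\Omega=(\mathbb Z/L\mathbb Z)^d$ and $n=L^d$. Let $A\ge0$ be a positive multiple of the graph Laplacian, so $A$ is translation invariant and $A\mathbf 1=0$. The case $d=0$, $A=0$ is a single particle. Matrices indexed by $\Omega$ act on $(\mathbb R^N)^\Omega$ by tensoring with $I_N$. For a mass $\mu>0$ let
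$$H(u)=\tfrac12\langle u,(\mu+A)u\rangle+\sum_{x\in\Omega}V_x(u_x),\qquad u\in(\mathbb R^N)^\Omega .$$
The $V_x$ are independent copies of a centered Gaussian field $V$ with $V(0)=0$ and
$$\mathbb E(V(u)-V(u'))^2=2Nf\Big(\frac{|u-u'|^2}{2N}\Big),\qquad f(r)=\int_{(0,\infty)}(1-e^{-\omega r})\,\nu(d\omega).\tag{1}$$
We assume $0<\int(\omega+\omega^4)\,\nu(d\omega)<\infty$, which is the smoothness assumption of [XZ].

A stationary field with covariance $NB(|u-u'|^2/N)$ corresponds to finite $\nu$, with $f(r)=B(0)-B(2r)$. Infinite $\nu$ gives long-range disorder. A linear term in $f$ would add an independent random force. Translating $u$ removes that force, so our results on the Hessian cover this case too.

Put
$$b=-f'',\qquad J^2=b(0),\qquad R_j(\kappa)=\tfrac1n\operatorname{Tr}(\kappa+A)^{-j}.$$
Let $K:(0,\infty)\to(0,\infty)$ be the inverse function of $R_1$. It is decreasing and strictly convex, with $K'(R_1(\kappa))=-1/R_2(\kappa)$. The *Larkin mass* $\mu_c$ solves $J^2R_2(\mu_c)=1$. Write $\chi_c=R_1(\mu_c)$ and $\bar\chi=R_1(\mu)$.

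### 1.2 Previous results

Using replicas, Fyodorov and Le Doussal [FL1, FL2] predicted that as $N\to\infty$ with $L$ fixed, the Hessian at the global minimum has a deformed semicircle law with an explicit shift $\mu_{\rm eff}$. For $\mu<\mu_c$ they predicted two behaviours:

- with full replica symmetry breaking (RSB), the spectrum is gapless;
- with non-marginal one-step RSB, there is a gap, which vanishes like $(\mu_c-\mu)^4$.

The best rigorous result I know is that of Xu and Zeng [XZ], who build on [BBM]. For $\mu>\mu_c$ they prove the limiting law for the particle and for the manifold with stationary disorder. For the particle they also prove convergence of the smallest eigenvalue. Their first-moment method needs vanishing complexity, and they leave $\mu<\mu_c$ open.

Ben Arous and Kivimae [BK1, BK2, BK3] computed the free energy and the overlap law at positive temperature. For spherical spin glasses, Sellke [Se] related marginal stability to full RSB and excluded outliers for even models.

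Le Doussal and Wiese [LW], and Le Doussal, Müller and Wiese [LMW], predicted a closed large-$N$ equation for the disorder correlator of the functional renormalization group (FRG). They also predicted when it has a cusp. I know of no mathematical proof of these predictions.

### 1.3 New results

Let $\mathcal C$ be the set of continuous, concave, nondecreasing functions $\psi:[0,\infty)\to[0,\bar\chi]$. Define
$$\mathcal P(\psi)=\frac12\int_0^\infty\big[K(\psi(r))-\mu+b(r)\psi(r)\big]\,dr .$$

**Theorem 1 (energy).** The functional $\mathcal P$ has a unique minimizer $\chi\in\mathcal C$. It satisfies $\chi(0)>0$, and $r_*=\min\{r:\chi(r)=\bar\chi\}$ is finite. Moreover $\min H/(nN)\to-\mathcal P(\chi)$ in $L^1$.

Set
$$\mu_{\rm eff}=K(\chi(0))+J^2\chi(0),\qquad \ell_c=\mu_c+J^2\chi_c,\qquad \lambda_-=\mu_{\rm eff}-\ell_c .$$
The function $y\mapsto K(y)+J^2y$ has its unique minimum $\ell_c$ at $\chi_c$. Hence $\lambda_-\ge0$, with equality exactly when $\chi(0)=\chi_c$.

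For a symmetric matrix $T$ on $(\mathbb R^N)^\Omega$ and $\operatorname{Im}z>0$, let $\mathcal G_{xy}(T,z)$ be $N^{-1}$ times the trace of the $(x,y)$ block of $(T-z)^{-1}$.

**Theorem 2 (Hessian).** Let $\mu>0$, let $\eta_N\downarrow0$, and put $\mathcal S=\{u:H(u)\le\min H+\eta_NN\}$. The following limits hold in probability, uniformly over $u\in\mathcal S$.

(a) For $\operatorname{Im}z>0$,
$$\mathcal G(\nabla^2H(u),z)\to(A+\mu_{\rm eff}-z-J^2s)^{-1},$$
where $s$ is the unique solution with $\operatorname{Im}s>0$ of $s=\frac1n\operatorname{Tr}(A+\mu_{\rm eff}-z-J^2s)^{-1}$. Thus the spectral measure of $\nabla^2H(u)$ converges to the free convolution of the semicircle law of variance $J^2$ with the spectral measure of $A+\mu_{\rm eff}$.

(b) $\lambda_{\min}(\nabla^2H(u))\to\lambda_-$, which is the lower edge of that limit.

To describe the phases, define $\kappa(r)$ by $b(r)R_2(\kappa(r))=1$, and put
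$$\phi(r)=R_1(\kappa(r)),\qquad \Theta(r)=3-\frac{3R_2R_4}{2R_3^2}(\kappa(r))-\frac{b\,b''}{b'^2}(r).$$
For $\mu<\mu_c$ let $r_\mu$ solve $\kappa(r_\mu)=\mu$.

**Theorem 3 (the gap).**

(a) $r_*=0$ if and only if $\mu\ge\mu_c$. In that case $\chi\equiv\bar\chi$.

(b) If $\chi$ is not affine on any interval $[0,s]$ with $s>0$, then $\lambda_-=0$.

(c) *Full or marginal RSB.* If $\mu<\mu_c$ and $\Theta\le0$ on $[0,r_\mu]$, then $\chi=\min(\phi,\bar\chi)$, $\lambda_-=0$ and $b(r_*)R_2(\mu)=1$.

(d) *One-step RSB.* If $\mu<\mu_c$ and $\Theta>0$ on $[0,r_*]$, then $\chi$ is affine on $[0,r_*]$, $\lambda_->0$ and $b(r_*)R_2(\mu)<1$.

(e) If $\Theta(0)>0$, then (d) applies for $\mu$ slightly below $\mu_c$, and as $\mu\uparrow\mu_c$,
$$\lambda_-\sim\frac{\Theta(0)^2}{36}\Big(\frac{R_3(\mu_c)}{R_2(\mu_c)}\Big)^3(\mu_c-\mu)^4 .$$

For $d=0$ and $b(r)=c(1+r)^{-1-\gamma}$, the function $\Theta$ has the sign of $\gamma-1$. This gives the three cases of [FL1]: long-range, logarithmic and short-range. If the $R_j$ are replaced by their continuum values, then $R_3/R_2=(4-d)/(4\kappa)$ and $\Theta=\frac{2(3-d)}{4-d}-bb''/b'^2$. Parts (c) and (e) then become the criterion and the quartic law of [FL2], with the same constant.

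The FRG studies the ground state energy as a function of the center $w\in\mathbb R^N$ of the confining well:
$$\hat V(w)=\min_u\Big[\tfrac12\langle u,(\mu+A)u\rangle+\sum_xV_x(u_x+w)\Big].$$
Let $u^w$ be the minimizer. The pinning force is $F(w)=\nabla\hat V(w)=-\mu\sum_xu^w_x$.

**Theorem 4 (renormalized disorder).** For $\rho>0$ there is a unique $r(\rho)>r_*$ with
$$r(\rho)=\rho+r_*+R_2(\mu)\,[f'(r_*)-f'(r(\rho))].$$
Put $\Delta(\rho)=f'(r(\rho))$. For deterministic $w$ with $|w|^2=2N\rho$,
$$\frac{\langle F(0),F(w)\rangle}{nN}\to\Delta(\rho)\ \text{ in }L^2,\qquad \frac{\mathbb E(\hat V(w)-\hat V(0))^2}{2nN}\to\int_0^\rho\Delta .$$
If $b(r_*)R_2(\mu)=1$, then $\Delta$ has a cusp, linear in $|w|$:
$$\Delta(0+)-\Delta(\rho)\sim\big(2b(r_*)^3\rho/|b'(r_*)|\big)^{1/2}\qquad(\rho\downarrow0).$$
Otherwise this difference is $O(\rho)$. Finally, $|F(0)|^2/(nN)$ converges in probability to a constant. This constant equals $\Delta(0+)$ if $\mu\ge\mu_c$ and is strictly larger if $\mu<\mu_c$.

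In particular,
$$\Delta(\rho)=f'\big(\rho+r_*+R_2(\mu)[\Delta(0+)-\Delta(\rho)]\big).$$
For $r_*=0$ this is the zero-temperature equation of [LW]. Below the Larkin mass, RSB enters only through the number $r_*$, as [LMW] predicted. Theorem 3 gives a cusp in case (c) and none in case (d).

Throughout, $L$ is fixed. We do not treat the continuum limit or the regime $|w|=O(1)$ of [LMW].

### 1.4 Method

We take three ideas from [BK2].

1. Observables are identified by perturbing the covariance in the Parisi formula. For spin glasses this goes back to Talagrand and Panchenko.
2. Translation invariance lets one order parameter serve all sites.
3. The functional is affine under a joint shift of the radius and the Parisi measure. So distances, rather than overlaps, are the natural variables.

The new observation is that the scalar part of $\nabla^2V$ is an observable of the first kind: adding a multiple of it to $V$ only changes $\nu$. A separate Gaussian comparison excludes outliers. Theorem 4 is proved for large $\rho$ and then continued analytically.

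The only non-classical result we use is the free energy formula of [BK1, BK2], stated in Section 4.2.

## 2. The variational problem

This problem is analogous to the zero-temperature spherical problems of [CS, JT].

The integrand of $\mathcal P$ is nonnegative, and $\mathcal P(\bar\chi)<\infty$. Helly's theorem and Fatou's lemma give a minimizer $\chi$. It is unique because $K$ is strictly convex. Finiteness of $\mathcal P(\chi)$ forces $\chi(\infty)=\bar\chi$. Hence
$$\chi(r)=\bar\chi-\int(s-r)_+\,\tau(ds)$$
for a nonnegative measure $\tau$ on $(0,\infty)$ with $\int s\,\tau(ds)\le\bar\chi$.

*Suppose $\chi(0)<\chi_c$. Then $\chi$ is affine near $0$.* Indeed, choose $s>0$ with $\chi(s)<\chi_c$, and replace $\chi$ on $[0,s]$ by its left tangent line at $s$. The new function is in $\mathcal C$, and on $[0,s]$ it lies between $\chi$ and $\chi_c$. Since $b\le J^2$, the map $y\mapsto K(y)+b(r)y$ is strictly decreasing on $(0,\chi_c]$. By minimality the replacement changed nothing.

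It follows that $\chi(0)>0$. Otherwise $\chi$ would be linear near $0$, and $K(y)\ge1/(ny)$ would give $\mathcal P(\chi)=\infty$.

Define
$$\Phi(s)=\int_0^s(s-r)\,[b(r)+K'(\chi(r))]\,dr,\qquad \Sigma(r)=\int_r^\infty b\chi',\qquad Z=\{0\}\cup\operatorname{supp}\tau .$$

**Lemma 5.** We have $\Phi\le0$. The set $Z$ is compact, with $\max Z=r_*$. On $Z$,
$$\Phi=\Phi'=0,\qquad \Phi''\le0,\qquad \mu+\Sigma=K(\chi).\tag{2}$$
Moreover,
$$-\int_0^\infty b'\chi=\mu_{\rm eff}-\mu,\tag{3}$$
$$q:=r_*+f'(r_*)R_2(\mu)=\int_0^\infty b\,R_2(\mu+\Sigma)\,dr.\tag{4}$$

*Proof.* For small $\epsilon>0$, the functions $\chi-\epsilon(s-\cdot)_+$ and $\chi+\epsilon\int_{(0,T]}(s-\cdot)_+\tau(ds)$ belong to $\mathcal C$. Differentiating $\mathcal P$ along them gives $\Phi(s)\le0$ and $\int_{(0,T]}\Phi\,d\tau\ge0$. Thus $\Phi=0$ on $Z$.

The function $\Phi$ is $C^2$ and nonpositive, with $\Phi'(0)=0$. So $\Phi'=0$ and $\Phi''\le0$ on $Z$. As $s\to\infty$ we have $\Phi''(s)\to K'(\bar\chi)<0$, so $Z$ is bounded.

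For $s\in Z$, Fubini's theorem gives
$$\int_s^\infty\Phi''\chi'=\int_{(s,\infty)}[\Phi'(t)-\Phi'(s)]\,\tau(dt)=0.$$
The left side equals $\Sigma(s)+\mu-K(\chi(s))$, which completes (2). Integration by parts gives $-\int b'\chi=J^2\chi(0)+\Sigma(0)$, which is (3).

For (4) we must show $\int_0^{r_*}bR_2(\mu+\Sigma)=r_*$. On a component $(s,t)$ of $[0,r_*]\setminus Z$, the slope $\chi'$ is a constant $m>0$. There $\frac d{dr}R_1(\mu+\Sigma)=m\,bR_2(\mu+\Sigma)$. By (2), the integral over $(s,t)$ is $(\chi(t)-\chi(s))/m=t-s$. At a non-isolated point of $Z$ we have $\Phi''=0$, so the integrand equals $1$. Isolated points are countable, and (4) follows. ∎

**Proof of Theorem 3.** We have $K'(\phi)=-b$. So $\phi(r)$ minimizes $K(y)+b(r)y$ over $y>0$, and $\Phi''=K'(\chi)-K'(\phi)$. Also $\phi(0)=\chi_c$. At the point $\phi(r)$,
$$K''=\frac{2R_3}{R_2^3},\qquad K'''=\frac{6R_2R_4-12R_3^2}{R_2^5},$$
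with the $R_j$ evaluated at $\kappa(r)$. Differentiating $K'(\phi)=-b$ twice gives
$$\phi'=-\frac{b'}{K''}>0,\qquad \phi''=\frac{b'^2}{bK''}\,\Theta .\tag{5}$$
The inequality $\Phi''(0)\le0$ says that $\chi(0)\le\chi_c$.

(a) If $\mu\ge\mu_c$, then $\bar\chi\le\phi$, so the constant $\bar\chi$ minimizes the integrand pointwise. Conversely, $r_*=0$ gives $\bar\chi=\chi(0)\le\chi_c$.

(b) We showed above that $\chi(0)<\chi_c$ makes $\chi$ affine near $0$.

(c) By (5), $\min(\phi,\bar\chi)$ is in $\mathcal C$, and it minimizes the integrand pointwise. Hence $\chi(0)=\chi_c$ and $r_*=r_\mu$.

(d) The function $\chi-\phi$ is strictly concave on $[0,r_*]$, so $\Phi''$ has at most two zeros there. By (2) and Rolle's theorem, $\Phi''$ has two zeros strictly between any two points of $Z$. Therefore $Z=\{0,r_*\}$, and $\Phi''(0)$ and $\Phi''(r_*)$ are strictly negative. These are the three claims.

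(e) From $\Phi'(r_*)=0$ and $\Phi''\le b-1/R_2(\mu)$ we get
$$\frac1{r_*}\int_0^{r_*}b\ \ge\ \frac1{R_2(\mu)}\ \to\ b(0)\qquad(\mu\uparrow\mu_c).$$
So $r_*\to0$, and (d) applies. The affine function $\chi$ meets $\phi$ at two points $t_1r_*$ and $t_2r_*$ of $(0,r_*)$. The error formula for linear interpolation gives, uniformly in $t\in[0,1]$,
$$(\chi-\phi)(tr_*)=-\tfrac12(\phi''(0)+o(1))\,r_*^2\,(t-t_1)(t-t_2).$$
Multiplying by $K''(\chi_c)+o(1)$ gives $\Phi''(tr_*)$, which by (2) is orthogonal to $1$ and $t$ on $[0,1]$. Hence $(t-t_1)(t-t_2)\to t^2-t+\frac16$. Evaluating at $t=0$ and $t=1$,
$$\chi_c-\chi(0)\sim\tfrac1{12}\phi''(0)r_*^2,\qquad \phi'(0)r_*\sim\bar\chi-\chi_c\sim R_2(\mu_c)(\mu_c-\mu).$$
Insert these and (5) into $\lambda_-\sim\frac12K''(\chi_c)(\chi_c-\chi(0))^2$. ∎

For $d=0$ and $\chi=1/\mu-v(r_*-r)_+$, equation (3) reads
$$\mu_{\rm eff}=\mu+\frac{J^2}\mu+v\int_0^{r_*}(b-J^2).$$
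The conditions $\Phi'(r_*)=\Phi(r_*)=0$ read
$$\frac{\mu^2r_*}{1-\mu vr_*}=\int_0^{r_*}b,\qquad \frac1v\log(1-\mu vr_*)=-\mu r_*-v\int_0^{r_*}rb\,dr .$$
These are the one-step equations of [FL1].

## 3. Gaussian preliminaries

Below, "whp" means with probability tending to one, and random $o(\cdot)$ terms are meant in probability. Constants $c,C$ do not depend on $N$.

We use Gaussian concentration, including the Borell–TIS inequality. We also use the Sudakov–Fernique inequality [AT]: if two Gaussian processes have the same mean function, the one with larger increment variances has the larger expected supremum. Comparison with a linear field shows that a centered Gaussian process $Y$ on $\mathbb R^D$ with $\mathbb E(Y(u)-Y(u'))^2\le\sigma^2|u-u'|^2$ satisfies
$$\mathbb E\sup_{|u|\le a}|Y(u)-Y(0)|\le2\sigma a\sqrt D.\tag{6}$$

**Splitting the Hessian.** Let $\xi,\xi'$ be independent white noises on $(0,\infty)\times\mathbb R^N$ with intensity $N\nu(d\omega)\,\mathcal N(0,\frac\omega NI)(dk)$. Write
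$$\mathcal F[a](u)=\int a\cos\langle k,u\rangle\,d\xi+\int a\sin\langle k,u\rangle\,d\xi'.$$
We realize $V$ as $\mathcal F[1]$ with $\cos$ replaced by $\cos-1$. Put $U=\mathcal F[-\omega]$ and $G=\mathcal F[\frac\omega NI-kk^{\mathsf T}]$. Then
$$\nabla^2V(u)=G(u)+\frac{U(u)}N\,I.\tag{7}$$
For fixed $u$, the matrix $G(u)$ is a GOE matrix:
$$\mathbb EG_{ij}G_{kl}=\frac{J^2}N(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}).$$
The field $V+\epsilon U$ satisfies (1) with the measure $(1-\epsilon\omega)^2\nu(d\omega)$. Its function $b$ is therefore
$$b_\epsilon=b+2\epsilon b'+\epsilon^2b''.\tag{8}$$
We use independent copies $(V_x,U_x,G_x)$, and write $\mathbf G(u)=\bigoplus_xG_x(u_x)$.

**A crude Lipschitz bound.** By the moment assumption, the fields $\partial_lV$ and $\partial_lG_{ij}$ have variance at most $C$ and increment variance at most $C|u-u'|^2$. By (6), each has expected supremum $O(N)$ in absolute value on a ball of radius $O(\sqrt N)$. Sum over the entries and apply Markov's inequality. For each fixed $a$,
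$$\text{whp }V\text{ and }G\text{ are }N^5\text{-Lipschitz on }\{|u|\le a\sqrt N\},\tag{9}$$
with the Hilbert–Schmidt norm on matrices.

**Localization.** Let $X(u)=\sum_xV_x(u_x)$. By (6) and Borell–TIS,
$$\mathbb P\Big(\sup_{|u|\le a\sqrt N}|X|\ge(C+t)aN\Big)\le2e^{-cNt^2}.$$
Sum over dyadic shells. There is $M$ such that for all $a\ge M$,
$$\mathbb P\big(\exists u:\ |u|\ge a\sqrt N,\ |X(u)|\ge\tfrac\mu4|u|^2\big)\le Ce^{-cNa^2}.$$
Thus $H$ grows quadratically. Its minimizer $u^0$ is almost surely unique by [KP, Lemma 2.6].

Since $H(0)=0$, whp $\mathcal S\subset\mathbb B:=\{|u|\le M\sqrt N\}$. Also $|u^0|^2/N$ and $\min H/N$ have bounded moments of every order. Borell–TIS on $\mathbb B$ now gives
$$(\min H-\mathbb E\min H)/N\to0\quad\text{in }L^1.\tag{10}$$

## 4. The ground state energy

### 4.1 A comparison bound

The next lemma is a zero-temperature bound of Guerra type [Gu], in the form of Aizenman, Sims and Starr [ASS]. It is written in terms of distances and needs no constraint on the norms $|u_i|$.

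Let $I$ be a finite set. For $i\in I$ let $f_i$ have the form (1), with $\int(\omega+\omega^2)\,d\nu_i<\infty$. Put $b_i=-f_i''$, $\Sigma_i(r)=\int_r^\infty b_i\chi'$ and $\boldsymbol\Sigma=\operatorname{diag}(\Sigma_i)$. Let $E$ be a symmetric $I\times I$ matrix with $E+\operatorname{diag}f_i'(r_*)\ge0$. For a positive definite $I\times I$ matrix $Q$ define
$$\mathcal M(Q)=\frac12\sum_i\int_0^\infty\Big[b_i(r)\,\big[(Q+\boldsymbol\Sigma(r))^{-1}\big]_{ii}+\Sigma_i(r)\Big]dr+\frac12\operatorname{Tr}(EQ^{-1}).$$

**Lemma 6.** (a) Let $X$ be a continuous centered Gaussian process on $S\subset(\mathbb R^N)^I$. Suppose that, with $h=u-u'$,
$$\mathbb E(X(u)-X(u'))^2\le\sum_i2Nf_i\Big(\frac{|h_i|^2}{2N}\Big)+\langle h,Eh\rangle .$$
Then
$$\mathbb E\sup_S\big[X(u)-\tfrac12\langle u,Qu\rangle\big]\le N\mathcal M(Q)+O(\sqrt N).$$
The error term depends only on $|I|$ and on upper bounds for $f_i'(0)$, $\|E\|$ and $\|Q^{-1}\|$.

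(b) If $I=\Omega$ and $E=0$, then
$$\mathcal M(\mu+A)\le n\mathcal P(\chi)+\frac12\sum_x\int_0^\infty(b_x-b)\chi .$$

*Proof.* The proof does not use minimality of $\chi$. Piecewise linear interpolants of $\chi$ on $[0,r_*]$ converge uniformly, and their derivatives converge in $L^1$. All quantities above converge along them, and the error term below is uniform. So we may assume that $\chi'=m_j$ on $(r_{j-1},r_j)$, where
$$0=r_0<\dots<r_k=r_*,\qquad m_1>\dots>m_k>0 .$$
The case $k=0$ is allowed. By monotone convergence we may also take $S$ finite.

*(a), Step 1: the cascade.* Take a rooted tree of depth $k$ in which every internal vertex has countably many children. Leaves $\alpha$ have height $0$. The edges from a vertex of height $j$ to its children have *level* $j$. Label them by the points of an independent Poisson process of intensity $m_je^{-m_jt}dt$. Let $\ell_\alpha$ be the sum of the labels on the path to $\alpha$.

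For such a Poisson process $(t_l)$ and independent i.i.d. variables $Y_l$ with $\mathbb Ee^{m_jY_1}<\infty$,
$$\max_l(t_l+Y_l)\overset d=\max_lt_l+m_j^{-1}\log\mathbb Ee^{m_jY_1}.$$
Also $\mathbb Ee^{m\max_lt_l}<\infty$ for $0<m<m_j$.

Give the edges independent marks, identically distributed within each level. Let $\Psi_\alpha$ be a fixed function $\Psi$ of the marks on the path to $\alpha$. Induction from the leaves gives
$$\mathbb E\max_\alpha(\ell_\alpha+\Psi_\alpha)=c_0+T_k\cdots T_1\Psi,\qquad T_j(\cdot)=m_j^{-1}\log\mathbb E_je^{m_j(\cdot)}.\tag{11}$$
Here $\mathbb E_j$ integrates the mark of level $j$, and the finite constant $c_0$ does not depend on $\Psi$.

*Step 2: the comparison.* Write $p_{ij}=f_i'(r_j)$ and $\theta_i(r)=f_i(r)-rf_i'(r)$. Each edge of level $j$ carries independent centered Gaussian marks:

- $z_i\in\mathbb R^N$ and $y_i\in\mathbb R$ for $i\in I$, whose coordinates are independent with variance $p_{i,j-1}-p_{ij}$;
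- $e\in\mathbb R$, with variance $N\sum_i[\theta_i(r_j)-\theta_i(r_{j-1})]$.

Let $z_\alpha,y_\alpha,e_\alpha$ be the sums along the path. Independently, let $z_\circ$ be centered Gaussian with covariance $(E+\operatorname{diag}p_{ik})\otimes I_N$, and let $g_i$ be standard real Gaussians. Define
$$X_1(u,\alpha)=X(u)+\sum_i|u_i|y_{\alpha,i},$$
$$X_2(u,\alpha)=\langle z_\circ+z_\alpha,u\rangle+e_\alpha+\sum_i\sqrt{p_{i0}}\,|u_i|g_i .$$

Suppose the last common ancestor of $\alpha$ and $\alpha'$ has height $j$. Both increment variances between $(u,\alpha)$ and $(u',\alpha')$ contain the term $\sum_i(p_{i0}-p_{ij})(|u_i|^2+|u_i'|^2)$. What remains for $X_1$ is
$$\mathbb E(X(u)-X(u'))^2+\sum_i(p_{ij}-p_{ik})(|u_i|-|u_i'|)^2 .$$
What remains for $X_2$ is
$$\langle h,Eh\rangle+\sum_i\big[p_{ij}|h_i|^2+2N\theta_i(r_j)+p_{i0}(|u_i|-|u_i'|)^2\big].$$
Concavity gives $f_i(r)\le\theta_i(r_j)+p_{ij}r$, so $X_2$ has the larger increments. Add $\ell_\alpha-\frac12\langle u,(Q+\boldsymbol\Sigma(0))u\rangle$ to both processes and apply Sudakov–Fernique conditionally on $\ell$.

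*Step 3: the two suprema.* On the $X_1$ side, take $u$ to be the maximizer of $X(u)-\frac12\langle u,Qu\rangle$. It is independent of the tree. By (11), the $y$-terms contribute
$$\tfrac12\sum_i|u_i|^2\sum_jm_j(p_{i,j-1}-p_{ij})=\tfrac12\langle u,\boldsymbol\Sigma(0)u\rangle .$$
So this side is at least $c_0+\mathbb E\sup_S[X-\frac12\langle u,Qu\rangle]$.

On the $X_2$ side, put $\delta=N^{-1/2}$ and $Q_j=Q-\delta+\boldsymbol\Sigma(r_j)$. Use
$$\sqrt{p_{i0}}\,|u_i|g_i\le\frac\delta2|u_i|^2+\frac{p_{i0}g_i^2}{2\delta},$$
whose last term has mean $O(\sqrt N)$. Maximizing over all $u$ leaves $\frac12\langle\zeta,Q_0^{-1}\zeta\rangle+e_\alpha$, with $\zeta=z_\circ+z_\alpha$.

We have $Q_{j-1}-Q_j=m_j\operatorname{diag}(p_{i,j-1}-p_{ij})$. A Gaussian integral over the mark $z$ of level $j$ therefore gives, for any $\zeta$,
$$T_j\,\tfrac12\langle\zeta+z,Q_{j-1}^{-1}(\zeta+z)\rangle=\tfrac12\langle\zeta,Q_j^{-1}\zeta\rangle+\frac N{2m_j}\log\frac{\det Q_{j-1}}{\det Q_j}.$$
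The last term equals $\frac N2\sum_i\int_{r_{j-1}}^{r_j}b_i[(Q-\delta+\boldsymbol\Sigma)^{-1}]_{ii}\,dr$.

The marks $e$ contribute $\frac N2\sum_i\int rb_i\chi'=\frac N2\sum_i\int\Sigma_i$. Averaging over $z_\circ$ gives $\frac N2\operatorname{Tr}[(E+\operatorname{diag}p_{ik})(Q-\delta)^{-1}]$, where $p_{ik}=\int_{r_*}^\infty b_i$. The total is $c_0+N\mathcal M(Q-\delta)+O(\sqrt N)$, which proves (a).

*(b)* Put
$$D(r)=\log\det(K(\chi)+A)-\log\det(\mu+\boldsymbol\Sigma+A)+\chi\sum_x(\mu+\Sigma_x-K(\chi)).$$
By translation invariance, every diagonal entry of $(K(\chi)+A)^{-1}$ equals $\chi$. Concavity of $\log\det$ then gives $D\ge0$. Also $D(r_*)=0$. Differentiating gives $D'=\chi'\,\Xi$, where
$$\Xi=\sum_x\Big[b_x\big[(\mu+\boldsymbol\Sigma+A)^{-1}\big]_{xx}+\Sigma_x-(K(\chi)-\mu)-b_x\chi\Big].$$
The claim is $\int_0^\infty\Xi\le0$. Since $\Xi=0$ beyond $r_*$, this is clear for $k=0$. For $k\ge1$,
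$$\int_0^\infty\Xi=\sum_{j=1}^k\frac{D(r_j)-D(r_{j-1})}{m_j}=-\frac{D(0)}{m_1}-\sum_{j=1}^{k-1}D(r_j)\Big(\frac1{m_{j+1}}-\frac1{m_j}\Big)\le0.\qquad∎$$

### 4.2 Proof of Theorem 1

The statements about $\chi$ were proved in Section 2. Lemma 6 gives $\limsup\mathbb E(-\min H)/(nN)\le\mathcal P(\chi)$. By (10), only the matching lower bound remains.

We use the following theorem, rewritten in the variable $r=q-(\text{overlap})$. Put
$$\Lambda(y)=yK(y)-\tfrac1n\log\det(K(y)+A),\qquad\text{so that }\Lambda'=K.$$

**Theorem** (Ben Arous and Kivimae [BK2, Theorems 1.1 and 1.5]). *Let $\nu$ have compact support in $(0,\infty)$, and let $\beta>0$. Then*
$$\lim_{N\to\infty}\frac1{nN}\mathbb E\log\int e^{-\beta H(u)}du=\sup_{q>0}\inf_\zeta\mathcal P_{\beta,q}(\zeta).$$
*The infimum is over probability measures $\zeta$ with compact support in $[0,q)$. With $\psi(r)=\beta\int\min(r,q-t)\,\zeta(dt)$ and any sufficiently small $r_0>0$,*
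$$2\mathcal P_{\beta,q}(\zeta)=\log\frac{2\pi}\beta+\Lambda(\beta r_0)+\beta\Big[-\mu q+\int_{r_0}^qK(\psi)\,dr+\int_0^\infty b\psi\,dr\Big].$$

First let $\nu$ have compact support. Apply the theorem with mass $\mu+1/\beta$, and choose $q$ as in (4). On one hand,
$$\int e^{-\beta H(u)-|u|^2/2}du\le(2\pi)^{nN/2}e^{-\beta\min H}.$$
On the other hand $\psi(r)\le\beta r$, so for $r_0\le1/\beta$,
$$\Lambda(\beta r_0)+\beta\int_{r_0}^{1/\beta}K(\psi)\ge\Lambda(1).$$
Therefore
$$\liminf_N\frac{2\,\mathbb E(-\min H)}{nN}\ge\inf_\zeta\Big[-\mu q+\int_{1/\beta}^qK(\psi)+\int_0^\infty b\psi\Big]-o_\beta(1).$$

Use $K(\psi)\ge K(\chi)+K'(\chi)(\psi-\chi)$. The right side is uniformly bounded on $[0,1/\beta]$, because $\chi(0)>0$ and $0\le\psi\le1$ there. So the bracket is at least
$$2\mathcal P(\chi)+\int_0^\infty a\,(\psi-\chi)\,dr-O(1/\beta),\qquad a=b+K'(\chi)\mathbf 1_{[0,q]}.$$
Our choice of $q$ gives
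$$\int_0^\infty a=\Phi'(r_*)+f'(r_*)-\frac{q-r_*}{R_2(\mu)}=0.$$
It follows that $\int a\chi=-\int\Phi\,d\tau=0$. It also follows that $\int a(r)\min(r,s)\,dr=-\Phi(s)\ge0$ for $s\le q$, and hence $\int a\psi\ge0$. Letting $\beta\to\infty$ gives the lower bound.

For general $\nu$, restrict $\nu$ to $[1/T,T]$, and let $b_T\le b$ be the corresponding function. The discarded part of $V$ is independent and centered. By Jensen's inequality, discarding it can only decrease $\mathbb E(-\min H)$. It decreases $\min\mathcal P$ by at most $\frac12\bar\chi\int(b-b_T)$, which tends to $0$ as $T\to\infty$. ∎

## 5. Proof of Theorem 2

### Step 1: the scalar part

Fix a site $x$ and $\epsilon\in\mathbb R$. Replace $V_x$ by $V_x+\epsilon U_x$ at this site only. By (8), Lemma 6 and Borell–TIS,
$$\min_{\mathbb B}\big[H(u)+\epsilon U_x(u_x)\big]\ge-nN\mathcal P(\chi)-\epsilon N\int b'\chi-C\epsilon^2N-o(N).$$
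By Theorem 1, $H=-nN\mathcal P(\chi)+o(N)$ on $\mathcal S$. Using (3), we get uniformly on $\mathcal S$
$$\epsilon\,U_x(u_x)/N\ge\epsilon(\mu_{\rm eff}-\mu)-C\epsilon^2-o(1).$$
Take both signs of $\epsilon$ and then let $\epsilon\to0$. This shows $U_x(u_x)/N\to\mu_{\rm eff}-\mu$ uniformly on $\mathcal S$. By (7),
$$\sup_{u\in\mathcal S}\big\|\nabla^2H(u)-(A+\mathbf G(u)+\mu_{\rm eff})\big\|_{\rm op}=o(1).\tag{12}$$

### Step 2: the bulk

For fixed $u$, the matrix $A+\mathbf G(u)$ is Wegner's orbital model, whose spectrum is classical [KhP]. We recall the argument. Write $\mathcal G=\mathcal G(A+\mathbf G(u),z)$. Each entry is an $N^{-1/2}(\operatorname{Im}z)^{-2}$-Lipschitz function of $\mathbf G(u)$ in Hilbert–Schmidt norm. Therefore
$$\mathbb P(|\mathcal G_{xy}-\mathbb E\mathcal G_{xy}|>t)\le4e^{-cN^2t^2}.\tag{13}$$
Gaussian integration by parts in the identity $(A+\mathbf G-z)(A+\mathbf G-z)^{-1}=I$ gives
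$$[(A-z)\mathbb E\mathcal G]_{xy}-J^2\,\mathbb E[\mathcal G_{xx}\mathcal G_{xy}]=\delta_{xy}+O(1/N).$$
By translation invariance, $s_N=\mathbb E\mathcal G_{xx}$ does not depend on $x$. With (13) we obtain
$$\mathbb E\mathcal G=(A-z-J^2s_N)^{-1}+o(1).$$
Every limit point of $s_N$ thus solves Pastur's equation. That equation has a unique solution in the upper half-plane, the Stieltjes transform of the free convolution [Pa].

As in [Su], the speed $N^2$ in (13) makes the convergence uniform in $u$. The ball $\mathbb B$ has an $N^{-6}$-net with $e^{O(N\log N)}$ points. A union bound and (9) give uniform convergence on $\mathbb B$. Together with (12), this proves (a).

The free convolution of the semicircle law with the spectral measure of $A$ has lower edge $-\ell_c$ ([Bi]; see also [XZ]). So (a) implies $\lambda_{\min}(\nabla^2H(u))\le\lambda_-+o(1)$ uniformly on $\mathcal S$.

### Step 3: no outliers

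Consider one site, and put $W(u,v)=\langle v,G(u)v\rangle$. For $|v|^2,|v'|^2\le N$ write
$$h=u-u',\quad r=\frac{|h|^2}{2N},\quad p=\frac{\langle v,v'\rangle}N,\quad \sigma=\frac{\langle v,h\rangle}N,\quad \sigma'=\frac{\langle v',h\rangle}N.$$
For a polynomial $P$ and $k\sim\mathcal N(0,\frac\omega NI)$, we have
$$\mathbb E[P(k)e^{i\langle k,h\rangle}]=e^{-\omega r}\,\mathbb EP(k+i\omega h/N).$$
Applied to the definitions of $V$ and $G$, this gives
$$\mathbb E\,W(u,v)\,(V(u')-V(u))=Nb(r)\sigma^2\ge0,\tag{14}$$
$$\mathbb E\,W(u,v)W(u',v')=N\big[2b(r)p^2+4b'(r)p\sigma\sigma'+b''(r)\sigma^2\sigma'^2\big].\tag{15}$$

In (15) use $|p|\le1$, $|\sigma\sigma'|\le|h|^2/N$, $b''\ge0$, $|b'(r)|\le|b'(0)|$ and $b(0)-b(r)\le|b'(0)|r$. With $c_1^2=10|b'(0)|$,
$$\begin{aligned}\mathbb E(W(u,v)-W(u',v'))^2&\le\frac{2J^2}N\big(|v|^4+|v'|^4-2\langle v,v'\rangle^2\big)+c_1^2|h|^2\\&\le\frac{4J^2}N\big||v|v-|v'|v'\big|^2+c_1^2|h|^2 .\end{aligned}$$
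The second line exceeds the first by $\frac{2J^2}N[(|v|^2-|v'|^2)^2+2(|v||v'|-\langle v,v'\rangle)^2]$.

By (14), the increments $V(u)-V(u')$ and $W(u,v)-W(u',v')$ have covariance $-Nb(r)(\sigma^2+\sigma'^2)\le0$. So for $\epsilon>0$, the increments of $V(u)+\epsilon W(u,v)$ are dominated by those of
$$V(u)+\epsilon c_1\langle g,u\rangle+2\epsilon JN^{-1/2}|v|\langle g',v\rangle,$$
where $g,g'$ are independent standard Gaussian vectors. In this process $u$ and $v$ are decoupled.

Now sum over the sites, and put
$$Y=\min_{u\in\mathbb B,\ |v|^2=N}\big[H(u)+\epsilon\langle v,(A+\mathbf G(u))v\rangle\big].$$
Let $\zeta(v)_x=JN^{-1/2}|v_x|g'_x$. Sudakov–Fernique gives
$$\mathbb EY\ge\mathbb E\min_u\big[H(u)+\epsilon c_1\langle g,u\rangle\big]+\epsilon\,\mathbb E\min_{|v|^2=N}\big[\langle v,Av\rangle+2\langle\zeta(v),v\rangle\big].$$

For the first term, complete the square and use stationarity of the increments of $V$. It equals $\mathbb E\min H-\frac12\epsilon^2c_1^2nNR_1(\mu)$.

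For the second term, completing the square gives
$$\begin{aligned}\langle v,Av\rangle+2\langle\zeta,v\rangle&\ge-\mu_cN-\langle\zeta,(\mu_c+A)^{-1}\zeta\rangle\\&\ge-N\ell_c-CN\max_{x,y}\Big|\frac{\langle g'_x,g'_y\rangle}N-\delta_{xy}\Big|.\end{aligned}$$
Here we used that all diagonal entries of $(\mu_c+A)^{-1}$ equal $\chi_c$.

Thus $\mathbb EY\ge\mathbb E\min H-\epsilon N\ell_c-C\epsilon^2N-o(N)$. By Borell–TIS and (10), the same holds in probability without the expectations. For $u\in\mathcal S\cap\mathbb B$,
$$\epsilon N\lambda_{\min}(A+\mathbf G(u))\ge Y-\min H-\eta_NN.$$
Hence $\lambda_{\min}(A+\mathbf G(u))\ge-\ell_c-C\epsilon-o(1)$ uniformly on $\mathcal S$. Let $\epsilon\to0$ and use (12). This proves (b). ∎

## 6. Proof of Theorem 4

Put $\Gamma(r)=r+R_2(\mu)f'(r)$. The equation for $r(\rho)$ is $\Gamma(r)=\rho+q$, and $\Gamma(r_*)=q$. We have $\Gamma'=1-R_2(\mu)b$. Since $\Phi''(r_*)\le0$ and $b$ is strictly decreasing, $\Gamma'>0$ on $(r_*,\infty)$. So $r(\rho)$ exists and is unique, and $\Delta$ is real analytic on $(0,\infty)$.

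If $\Gamma'(r_*)>0$, then $r(\rho)-r_*=O(\rho)$. If $\Gamma'(r_*)=0$, then
$$\rho\sim\frac{|b'(r_*)|}{2b(r_*)}\,(r(\rho)-r_*)^2.$$
Since $\Delta(0+)-\Delta(\rho)\sim b(r_*)(r(\rho)-r_*)$, the statements about the cusp follow. It remains to prove the limits.

### Step 1: large $\rho$

We use a two-replica bound, as in work on chaos such as [CS]. Assume $\sqrt{2\rho}>2M+\sqrt{2r_*}+1$. For $\mathbf r\in[r_*,\infty)^\Omega$ let
$$S(\mathbf r)=\{(u,v)\in2\mathbb B\times2\mathbb B:\ |u_x-v_x-w|^2=2Nr_x\text{ for all }x\},$$
and put
$$X(u,v)=-\sum_x[V_x(u_x)+V_x(v_x+w)-V_x(w)].$$

If $|a-c|^2=|a'-c'|^2=2Nr_x$, then concavity of $f$ gives
$$\begin{aligned}\mathbb E(V(a)-V(a'))(V(c)-V(c'))&=N\Big[f\Big(\tfrac{|a-c'|^2}{2N}\Big)+f\Big(\tfrac{|a'-c|^2}{2N}\Big)-2f(r_x)\Big]\\&\le f'(r_x)\langle a-a',c-c'\rangle .\end{aligned}$$
So Lemma 6(a) applies on $S(\mathbf r)$, with $I=\Omega\times\{1,2\}$, $f_i=f$ and
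$$E=\begin{pmatrix}0&D_{\mathbf r}\\D_{\mathbf r}&0\end{pmatrix},\qquad D_{\mathbf r}=\operatorname{diag}f'(r_x).$$
The condition $E+f'(r_*)I\ge0$ holds because $r_x\ge r_*$.

Let $Q=\mu+A$ and $\mathbf Q=Q\oplus Q$. Then $\operatorname{Tr}(E\mathbf Q^{-1})=0$, so Lemma 6(b) gives $\mathcal M(\mathbf Q)\le2n\mathcal P(\chi)$. Fix a symmetric $I\times I$ matrix $T$. For small $\epsilon$, Taylor expansion gives, uniformly in $\mathbf r$,
$$\mathcal M(\mathbf Q+\epsilon T)\le2n\mathcal P(\chi)-\frac\epsilon2\operatorname{Tr}(TC_{\mathbf r})+C\epsilon^2,\tag{16}$$
where
$$C_{\mathbf r}=\int_0^\infty b\,(\mathbf Q+\Sigma)^{-2}dr+\mathbf Q^{-1}E\mathbf Q^{-1}.$$

Since $V$ has stationary increments, $u^w$ has the law of $u^0$. So whp both lie in $\mathbb B$. By Theorem 1, at $\mathbf u=(u^0,u^w)$,
$$X(\mathbf u)-\tfrac12\langle\mathbf u,\mathbf Q\mathbf u\rangle=2nN\mathcal P(\chi)+o(N).\tag{17}$$
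Move each $u^w_x$ by at most $N^{-6}$ so that $|u^0_x-u^w_x-w|\in N^{-6}\mathbb Z$. By (9), this preserves (17). By our choice of $\rho$, the new pair lies whp in $S(\mathbf r)$, where $\mathbf r$ belongs to a deterministic subset of $[r_*,\infty)^\Omega$ of polynomial size.

By Borell–TIS and a union bound, whp the bound of Lemma 6(a) holds for the suprema themselves, up to $o(N)$, for all these $\mathbf r$ at once. Comparing (16) with (17) gives
$$\epsilon\big(\langle\mathbf u,T\mathbf u\rangle/N-\operatorname{Tr}(TC_{\mathbf r})\big)\ge-2C\epsilon^2-o(1).$$
Let $T$ run through a basis, take both signs of $\epsilon$, and let $\epsilon\to0$. We obtain
$$\big(\langle\mathbf u_i,\mathbf u_j\rangle/N\big)_{i,j\in I}=C_{\mathbf r}+o(1).\tag{18}$$

The diagonal entries of $C_{\mathbf r}$ equal $q$, by (4). The law of $u^0$, and hence that of $u^w$, is rotation invariant. So $\langle w,u^0_x\rangle$ and $\langle w,u^w_x\rangle$ are $o(N)$. Expanding $|u^0_x-u^w_x-w|^2$ now gives
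$$r_x=\rho+q-\sum_y\big[(Q^{-1})_{xy}\big]^2f'(r_y)+o(1).$$
The weights in this sum add up to $R_2(\mu)$, and $f'$ is decreasing. Therefore
$$\Gamma(\max_xr_x)\le\rho+q+o(1),\qquad \Gamma(\min_xr_x)\ge\rho+q-o(1).$$
So every $r_x\to r(\rho)$. Since $Q\mathbf 1=\mu\mathbf 1$, equation (18) yields
$$\frac{\langle F(0),F(w)\rangle}{nN}\to\Delta(\rho),\qquad \frac{|F(0)|^2}{nN}\to f'(r_*)+\int_0^{r_*}\frac{\mu^2\,b}{(\mu+\Sigma)^2}\,dr .$$
By the moment bounds of Section 3, both limits hold in every $L^p$. The second limit and Theorem 3(a) give the last assertion of Theorem 4.

### Step 2: all $\rho$

We use Schoenberg's classical argument on radial positive definite functions. Complete monotonicity plays a similar role in Chatterjee's work on disorder chaos [Ch].

The configuration $(u^w_x+w)_x$ minimizes $H(u)-\mu\langle w,\sum_xu_x\rangle$. For each fixed $w$ this minimizer is almost surely unique, and $H$ grows quadratically. So at each fixed $w$, almost surely, $F$ is continuous and the locally Lipschitz function $\hat V$ has gradient $F$. By the moment bounds, $F$ is continuous in every $L^p$, and $\hat V$ is $C^1$ in mean square.

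For $p=1,2$ and $|w|^2=2N\rho$ put
$$\Delta_{N,p}(\rho)=\mathbb E\Big(\frac{\langle F(0),F(w)\rangle}{nN}\Big)^p=\frac{\mathbb E\langle F(0)^{\otimes p},F(w)^{\otimes p}\rangle}{(nN)^p}.$$
The field $F$ is stationary and rotation covariant. So this is a continuous, radial, positive definite function of $w$. By Bochner's theorem,
$$\Delta_{N,p}(\rho)=\int_{[0,\infty)}\mathbb E\cos\big(\sqrt{2s\rho}\,\sqrt N\vartheta_1\big)\,\pi_{N,p}(ds),$$
where $\vartheta$ is uniform on the unit sphere of $\mathbb R^N$. The nonnegative measures $\pi_{N,p}$ have bounded total mass.

The law of $\sqrt N\vartheta_1$ converges in total variation to the standard Gaussian. Hence, uniformly in $\rho\ge0$,
$$\Delta_{N,p}(\rho)=\int e^{-s\rho}\,\pi_{N,p}(ds)+o(1).$$
These Laplace transforms are analytic and uniformly bounded on $\{\operatorname{Re}\rho>0\}$. By Step 1 they converge to $\Delta(\rho)^p$ for all large real $\rho$. By Vitali's theorem they converge locally uniformly to an analytic function. This function equals $\Delta^p$ on all of $(0,\infty)$, because $\Delta$ is real analytic there. The cases $p=1$ and $p=2$ together give convergence in $L^2$ for every $\rho>0$.

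Finally, write $\mathbb E(\hat V(w)-\hat V(0))^2=2nN\hat f_N(|w|^2/2N)$. Since $\hat V$ has stationary increments and is $C^1$ in mean square, this function of $w$ is $C^2$, with Laplacian $2\,\mathbb E\langle F(0),F(w)\rangle$. The divergence theorem on the ball of radius $|w|$ gives
$$\hat f_N'(\rho)=\int_0^1\Delta_{N,1}(\rho\,t^{2/N})\,dt .$$
The right side is uniformly bounded and tends to $\Delta(\rho)$ for each $\rho>0$. Therefore $\hat f_N(\rho)\to\int_0^\rho\Delta$. ∎
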